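\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\ve{\varepsilon}
\def\dtv{d_{T\!V}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{De-Poissonization of the Plancherel measure\\
in total variation and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the error made when the size $n$ of a Plancherel random
partition is replaced by a Poisson variable. For the first $k$ rows,
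the total variation distance is of exact order
$\min\{1,(k^2/n)^{1/3}\}$, and the Charlier expansion holds to all
orders in this distance. The proof rests on three inequalities for
determinants. As an application, the expansion in powers of $n^{-1/3}$
for the longest increasing subsequence of a random permutation, derived
earlier under a hypothesis on complex zeros, is proved unconditionally
and uniformly. A local limit theorem and complete expansions of the mean
and the variance follow.
\end{abstract}

\section{Introduction}

Many random structures become tractable once their size $n$ is replaced
by a Poisson variable of mean $n$. One must then measure how far the new
structure is from the original. For independent trials this is the
classical problem of Poisson approximation, and the answer is known in
total variation and to all orders. Much less has been known for the
Plancherel measure on partitions, although the solution of Ulam's
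problem on increasing subsequences depends on this very step. We give
here the exact order of the total variation distance for any number of
rows, together with a complete asymptotic expansion. We then apply the
expansion to Ulam's problem.

\subsection{Background and review of earlier results}

We first recall the two lines of work that meet in this paper. Technical
comparisons are postponed to Section~\ref{sec:cd}.

\paragraph{From Poisson approximation to de-Poissonization.}
Throw $n$ independent points and observe only a region of probability
$\theta$. Prohorov \cite{Pro} showed that Poissonizing $n$ changes the
law of the observation by $O(\theta)$ in total variation. Le Cam
\cite{LC} and Barbour and Hall \cite{BH} treated unequal probabilities,
the latter with a matching lower bound. Zacharovas and Hwang \cite{ZH}
derived such estimates, and those of higher order, from a single growth
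condition on a generating function, by means of Charlier polynomials.
They named de-Poissonization as a further use of the idea, and this is
our starting point.

In de-Poissonization one knows the transform
$\tilde f(z)=e^{-z}\sum A_nz^n/n!$ and wants to recover $A_n$. Jacquet
and Szpankowski \cite{JS} justified the resulting Charlier expansion
under two conditions, one near the positive axis and one away from it;
see also \cite{HFZ}. These conditions are usually checked through a
recurrence satisfied by $A_n$.

\paragraph{Ulam's problem.}
The Plancherel measure on partitions $\lambda$ of $n$ and its
Poissonization are
\begin{equation}\label{def-P}
    M_n(\lambda):=\frac{(\dim\lambda)^2}{n!},\qquad
    P_z:=e^{-z}\sum_{n\ge0}\frac{z^n}{n!}\,M_n ,
\end{equation}
where $\dim\lambda$ counts standard Young tableaux. Under $M_n$, the
first row $\lambda_1$ is distributed as the length $L_n$ of the longest
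increasing subsequence of a uniform permutation of $n$ letters.
Hammersley \cite{Ham} introduced the Poissonized model. Logan and Shepp
\cite{LS} and Vershik and Kerov \cite{VK} proved that $L_n\sim2\sqrt n$.
Baik, Deift and Johansson \cite{BDJ} showed that
$(L_n-2\sqrt n)/n^{1/6}$ converges to the Tracy-Widom law $F$ \cite{TW}.
The limit law of any fixed number of rows was found in
\cite{Ok,BOO,Joh01}.

The passage from $P_n$ to $M_n$ in \cite{BDJ} uses Johansson's
monotonicity lemma \cite{Joh98}. This lemma moves $n$ by about
$\sqrt{n\log n}$, at a cost of order $n^{-1/6}\sqrt{\log n}$. The cost
exceeds every individual probability $\Pr(L_n=l)$, so the method gives
neither a correction term nor a local limit theorem. Baik and Jenkins
\cite{BJ} found the first correction for $P_n$. Forrester and Mays
\cite{FM} conjectured, on numerical evidence, that the correction for
$M_n$ is of order $n^{-1/3}$. Bornemann \cite{Bor} obtained the complete
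expansion for $P_n$. He transferred it to $M_n$ under an unproved
``tameness hypothesis'' on the complex zeros of
$z\mapsto P_z(\lambda_1\le l)$. See Table~\ref{tb1}.

\begin{table}[!h]
\begin{center}\small
\begin{tabular}{|c|c|c|c|}\hline
Source & Rows & Result for $M_n$ & Status\\ \hline\hline
\cite{BDJ} (1999) & $1$ & limit law and moments & proved\\ \hline
\cite{Ok,BOO,Joh01} (2000--01) & fixed $k$ & limit law & proved\\ \hline
\cite{FM} (2023) & $1$ & term of order $n^{-1/3}$ & conjectured\\ \hline
\cite{Bor} (2024) & $1$ & all orders & conditional\\ \hline
This paper & every $k$ & all orders, in total variation & proved\\ \hline
\end{tabular}
\end{center}
\caption{\emph{Some results on the first rows under the Plancherel
measure.}}\label{tb1}
\end{table}

\subsection{The approach and the main results}

Let $\dtv(n,k)$ be the total variation distance between the laws of
$(\lambda_1,\dots,\lambda_k)$ under $M_n$ and under $P_n$. We prove that
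\begin{equation}\label{main}
    c\,\theta\le\dtv(n,k)\le C\,\theta,\qquad
    \theta:=\min\left\{1,\Bigl(\frac{k^2}{n}\Bigr)^{1/3}\right\},
\end{equation}
for all $n,k\ge1$, with absolute positive constants $c$ and $C$. Thus
Poissonization is asymptotically invisible in the first $k$ rows if and
only if $k=o(\sqrt n)$; the whole partition has about $2\sqrt n$ rows.
Moreover, $2m$ terms of the Charlier expansion reduce the error to
$O(\theta^m)$. See Theorems~\ref{thm-rows} and \ref{thm-exact}.

For Ulam's problem we deduce that, for every $m$ and uniformly in $l$,
\[
    \Pr(L_n\le l)=F(t)+\sum_{1\le j<m}F_j(t)\,n^{-j/3}+O(n^{-m/3}),
    \qquad t=\frac{l-2\sqrt n}{n^{1/6}};
\]
see Theorem~\ref{thm-LIS}. A typical consequence is
\[
    \E L_n=2\sqrt n-1.771\ldots\,n^{1/6}+\frac12
    +0.0658\ldots\,n^{-1/6}+O(n^{-1/2}).
\]

The approach treats $P_z$ as an entire function whose values are
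measures. These complex measures are determinantal. We bound the total
variation of such a measure by the maximum of a determinant over the
unitary group, and we estimate that maximum by Hilbert-Schmidt norms.
This single device verifies both conditions of analytic
de-Poissonization. Near the positive axis, we replace the symbol of the
kernel by one that is almost the same for the first rows but has a much
smaller imaginary part. Away from the axis, we use the fluctuations of
the rows that are not observed. No information about zeros is needed.

\paragraph{Plan of the paper.}
Section~\ref{sec:tools} develops the tools. Three sections of
applications follow: expansions in total variation
(Section~\ref{sec:App1}), increasing subsequences
(Section~\ref{sec:App2}), and the lower bound in (\ref{main})
(Section~\ref{sec:App3}). Section~\ref{sec:cd} compares the results with
earlier ones.

Throughout, $c$ and $C$ are absolute positive constants that may change
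from line to line, and $\asymp$ denotes equality up to such constants.
For operators, $\|\cdot\|_1$ is the trace norm and $\|\cdot\|_2$ is the
Hilbert-Schmidt norm.

\section{The determinantal approach to de-Poissonization}
\label{sec:tools}

\subsection{Charlier polynomials and an estimate of Tauberian type}

Define the Charlier polynomials by
$(d/dz)^j(e^{-z}z^N)=C_j(z,N)e^{-z}z^N$. For $z>0$ they satisfy
\begin{equation}\label{ortho}
    \sum_{N\ge0}C_j(z,N)^2e^{-z}\frac{z^N}{N!}=\frac{j!}{z^j};
\end{equation}
see \cite{ZH}. Put
\[
    \tau_j(n):=n^jC_j(n,n)=n!\,[z^n](z-n)^je^z .
\]
Since $\sum_j\tau_j(n)x^j/j!=(1+x)^ne^{-nx}$, each $\tau_j$ is a
polynomial of degree at most $j/2$. The first four are $1,0,-n,2n$.

The following is a quantitative form of the theorem of \cite{JS}.

\begin{prop}\label{prop-dep}
Let $\tilde f(z)=e^{-z}\sum_N A_Nz^N/N!$ be entire, with values in a
Banach space. Fix $n\ge1$. Assume that, for some $\Lambda,\delta,b>0$,
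\begin{align*}
    \|\tilde f(z)\|&\le\Lambda
    &&(|z-n|\le\sqrt n/\delta),\\
    \|e^{z-n}\tilde f(z)\|&\le\Lambda e^{-b\sqrt n|\vartheta|}
    &&(z=ne^{i\vartheta},\ |\vartheta|\le\pi).
\end{align*}
Then, for every $m\ge1$,
\[
    \Bigl\|A_n-\sum_{j<2m}\frac{\tau_j(n)}{j!}\tilde f^{(j)}(n)\Bigr\|
    =O_{m,b}(\Lambda\delta^{2m}).
\]
\end{prop}
\begin{proof}
Let $R(z)$ be $\tilde f(z)$ minus its Taylor polynomial of degree $2m-1$
at $n$. By Cauchy's formula, the vector to be estimated is
\[
    \frac{n!\,e^n}{2\pi n^n}\int_{-\pi}^{\pi}
    e^{z-n}R(z)e^{-in\vartheta}\,d\vartheta\qquad(z=ne^{i\vartheta}),
\]
and $n!\,e^n/n^n\le e\sqrt n$. Put $v=\sqrt n|\vartheta|$. Then
$|z-n|\le\sqrt n\,v$ and $|e^{z-n}|\le e^{-v^2/5}$. The $j$th Taylor
coefficient has norm at most $\Lambda(\delta/\sqrt n)^j$. If
$\delta v\le1/2$, this gives $\|R(z)\|\le2\Lambda(\delta v)^{2m}$. If
$\delta v>1/2$, we bound $\tilde f$ and the polynomial separately. In
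both cases
\[
    \|e^{z-n}R(z)\|
    =O_m\bigl(\Lambda(\delta v)^{2m}(e^{-bv}+e^{-v^2/5})\bigr),
\]
and it remains to integrate over $v$.
\end{proof}

\subsection{Three inequalities for determinants}

\begin{lmm}\label{lm-coef}
Let $B_0,B_1$ be square matrices of the same size, and put
$p(V)=\det(B_0+(V\oplus0)B_1)$ for $V$ of size $d$. Then the sum of the
moduli of the coefficients of the polynomial $p(\diag(v_1,\dots,v_d))$
is at most the maximum of $|p(V)|$ over unitary $V$.
\end{lmm}
\begin{proof}
By continuity we may assume that $B_0$ is invertible. Then
$p(V)=\det B_0\cdot\det(1+VT)$, where $T$ is the upper left corner of
$B_1B_0^{-1}$. The coefficients of $\det(1+\diag(v)T)$ are the principal
minors of $T$. Those of order $j$ are the diagonal entries of the
exterior power $\bigwedge^jT$, so their moduli add up to at most
$\|\bigwedge^jT\|_1$. Summing over $j$ gives $\det(1+|T|)$. By the polar
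decomposition, this equals $\det(1+VT)$ for some unitary $V$.
\end{proof}

For a square matrix $L$, define
\[
    \cN(L):=\max_{V\text{ unitary}}\bigl|\det(1+(V-1)L)\bigr| .
\]

\begin{lmm}\label{lm-stab}
For all square matrices $L,H$ of the same size,
\[
    \cN(L+H)\le\cN(L)\exp\bigl(4\|H\|_1+2\|H\|_1^2\bigr).
\]
\end{lmm}
\begin{proof}
First, $|\det(V_0(1-L)+V_1L)|\le\cN(L)$ for all contractions $V_0,V_1$.
This is clear when both are unitary. The general case follows from the
maximum principle, if we regard their singular values as complex
variables in the unit disc.

Now let $V$ be unitary a    nd $D=(V-1)H$, so that $\|D\|_1\le2\|H\|_1$ and
\[
    1+(V-1)(L+H)=(1+D)(1-L)+(V+D)L .
\]
Put $G=(1+|D+D^*|+|VD^*+DV^*|+DD^*)^{1/2}$. Both $G^{-1}(1+D)$ and
$G^{-1}(V+D)$ are contractions. So the determinant of the last display
has modulus at most $\cN(L)\det G$. Finally,
$\det G\le\exp(\frac12\tr(G^2-1))\le\exp(2\|D\|_1+\frac12\|D\|_1^2)$.
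\end{proof}

\begin{lmm}\label{lm-proj}
Let $K$ be a bounded idempotent on a Hilbert space, and let $V$ be
unitary with $V-1$ of finite rank. Then
\begin{equation}\label{oblique}
    |\det(1+(V-1)K)|\le\exp\bigl(\tfrac14\|K-K^*\|_2^2\bigr).
\end{equation}
If $K=K^*$, then
\begin{equation}\label{orthogonal}
    |\det(1+(V-1)K)|\le\exp\bigl(-\tfrac14\|VK-KV\|_2^2\bigr).
\end{equation}
\end{lmm}
\begin{proof}
Let $Q$ be the orthogonal projection onto the range of $K$, and let $Z$
be the restriction of $KV$ to this range. The determinant equals
$\det(1+K(V-1)K)=\det Z$. Hence its squared modulus is at most
$\exp\tr(ZZ^*-1)$, and also at most $\exp\tr(Z^*Z-1)$.

Write $K=Q+T$, where $T=QT(1-Q)$. Then $ZZ^*\le KK^*=Q+TT^*$ and
$\|K-K^*\|_2^2=2\|T\|_2^2$, which proves (\ref{oblique}). If $K=Q$, the
two traces are $-\|QV(1-Q)\|_2^2$ and $-\|(1-Q)VQ\|_2^2$. Their sum is
$-\|VQ-QV\|_2^2$, which proves (\ref{orthogonal}).
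\end{proof}

\subsection{The discrete Bessel kernel}

Associate with $\lambda$ the set $S=\{\lambda_i-i:i\ge1\}\subset\Z$. Let
$J_x=J_x(2\beta)$ denote the Bessel function, and put
\begin{equation}\label{kernel}
    K_\beta(x,y):=\sum_{s\ge1}J_{x+s}J_{y+s}
    =\beta\,\frac{J_xJ_{y+1}-J_{x+1}J_y}{x-y},
\end{equation}
the second form being for $x\ne y$. Write $K^W$ for the restriction of a
kernel $K$ to $W\times W$. The theorem of \cite{BOO,Joh01} states that,
for every finite $W\subset\Z$,
\begin{equation}\label{gen}
    \int\prod_{x\in S\cap W}v_x\,dP_{\beta^2}
    =\det\bigl(1+(\diag(v)-1)K_\beta^W\bigr).
\end{equation}
Both sides are entire in $\beta$, so (\ref{gen}) holds for all
$\beta\in\C$. For real $\beta$, the operator $K_\beta$ is an orthogonal
projection on $\ell^2(\Z)$, and the number of points of $S$ in
$[a,\infty)$ is distributed as a sum of independent Bernoulli variables
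\cite{HKPV}.

For a function $\omega$ on $\R/2\pi\Z$ with Fourier coefficients
$\hat\omega(j)$, let $T_\omega$ be the operator with matrix
$\hat\omega(x-y)$. Let $\Pi$ be the projection onto the negative
coordinates. If $\Phi$ is smooth and odd and $\omega=e^{i\Phi}$, then
$1/\omega(\phi)=\omega(-\phi)$. Hence the idempotent
$K[\Phi]:=T_\omega\Pi T_\omega^{-1}$ has the kernel
$\sum_{s\ge1}\hat\omega(x+s)\hat\omega(y+s)$, and
\begin{equation}\label{hankel}
    K[\Phi]^{[a,\infty)}=A^2,\qquad
    A=\bigl(\hat\omega(a+1+i+j)\bigr)_{i,j\ge0}.
\end{equation}
In particular $K_\beta=K[2\beta\sin]$.

\section{Applications. I. Expansions in total variation}
\label{sec:App1}

We first observe $S$ in a window $[a,\infty)$ at the edge, and pass to
rows afterwards. Let $\alpha$ and $w$ be positive reals with
$\alpha^{1/3}\le w\le\alpha/2$, and set
\[
    a:=\lceil2\alpha-w\rceil,\qquad \rho:=\sqrt{w/\alpha},\qquad
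    \kappa:=w\rho=\alpha\rho^3,\qquad
    \cI:=[\alpha-1/\rho,\alpha+1/\rho].
\]
Note that $1\le\kappa\le w$ and $1/\rho=w/\kappa$. Let $X_a$ be the
number of points of $S$ in the window. For a complex measure $\mu$ on
partitions, $\|\mu\|_a$ denotes the total variation norm of its image
under $\lambda\mapsto S\cap[a,\infty)$.

\subsection{Lemmas}

\begin{lmm}\label{lm-bessel}
For $0\le\beta\le2\alpha$ and $0<\tau\le2\alpha^{-1/3}$,
\begin{equation}\label{laplace}
    \sum_{x\in\Z}e^{\tau(x-2\alpha)}J_x^2
    \asymp\frac{e^{2\tau(\beta-\alpha)}}{\sqrt{1+\beta\tau}} .
\end{equation}
There is an absolute constant $\kappa_0$ such that, if
$\kappa\ge\kappa_0$ and $\beta\in\cI$, then
\begin{equation}\label{count}
    \sum_{x\ge2\alpha-w/2}J_x^2\ge c\rho,\qquad
    \int X_a\,dP_{\beta^2}\asymp\kappa .
\end{equation}
\end{lmm}
\begin{proof}
By Parseval's identity, $\sum_xe^{\tau x}J_x^2=I_0(4\beta\sinh(\tau/2))$.
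The argument of $I_0$ is $2\beta\tau+O(1)$, and
$I_0(s)\asymp e^s/\sqrt{1+s}$. This proves (\ref{laplace}).

Take $\tau=b/w$, where $b\ge1$ is a constant, and let
$\kappa_0\ge\max\{8,b^{3/2}\}$. For $\beta\in\cI$, the sum in
(\ref{laplace}) is then $\asymp(\alpha\tau)^{-1/2}$ at each of $\tau/2$,
$\tau$ and $2\tau$. Using $\tau/2$, we see that the terms with
$x<2\alpha-w/2$ contribute at most $Ce^{-b/4}(\alpha\tau)^{-1/2}$ to the
sum at $\tau$. For large $b$ this is less than half of the total. The
Cauchy-Schwarz inequality, applied to the other terms and combined with
the estimate at $2\tau$, gives the first part of (\ref{count}).

The mean of $X_a$ is $\sum_{x>a}(x-a)J_x^2$. It is at least $cw\rho$ by
the first part, and at most $Cw\rho$ by (\ref{laplace}) with $\tau=1/w$.
\end{proof}

The next lemma is the main step. The full variation norm of
$P_{\beta^2}$ is $e^{2(\Im\beta)^2}$, but the window sees very little of
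this growth.

\begin{lmm}\label{lm-in}
If $\beta\in\C$ and $|\beta-\alpha|\le1/\rho$, then
$\|P_{\beta^2}\|_a\le C$.
\end{lmm}
\begin{proof}
By the preceding remark we may assume that $\rho\le1/4$. Write
$\beta=\alpha+u$. Let $\psi_0$ be the odd, continuous, $2\pi$-periodic
function that equals $2\sin\phi$ on $[0,6\rho]$, is affine on
$[6\rho,12\rho]$, and vanishes on $[12\rho,\pi]$. Let $g$ be the centred
normal density with standard deviation $\sigma:=\rho/\sqrt\kappa$, and
put
\[
    \psi:=e^{\sigma^2/2}\,\psi_0*g,\qquad
    \widetilde K:=K[2\alpha\sin+u\psi].
\]
The function $\psi$ is entire, odd, periodic, and real on $\R$. We claim
that
\begin{equation}\label{claims}
    \|\widetilde K-\widetilde K^*\|_2\le C,\qquad
    \|(K_\beta-\widetilde K)^{[a,\infty)}\|_1\le C.
\end{equation}
Granting this, let $W\subset[a,\infty)$ be finite. By (\ref{oblique}) we
have $\cN(\widetilde K^W)\le C$. Hence $\cN(K_\beta^W)\le C$ by
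Lemma~\ref{lm-stab}. By (\ref{gen}) and Lemma~\ref{lm-coef}, the image
of $P_{\beta^2}$ under $\lambda\mapsto S\cap W$ has norm at most $C$.
The lemma follows on letting $W$ increase to $[a,\infty)$.

\emph{The first bound in (\ref{claims}).} On the real circle we have
$|\psi|\le C\rho$, $\|\psi\|_{L^2}\le C\rho^{3/2}$ and
$\|\psi'\|_{L^2}\le C\rho^{1/2}$. Let $\chi=e^{(\Im u)\psi}$. Then
$\chi$ and $1/\chi$ are bounded by $C$, and $\widetilde K$ is unitarily
equivalent to $T_\chi^{-1}\Pi T_\chi$. Moreover,
\[
    \|\Pi T_\chi-T_\chi\Pi\|_2^2=\sum_j|j||\hat\chi(j)|^2
    \le\|\chi-1\|_{L^2}\|\chi'\|_{L^2}\le C|u|^2\rho^2\le C.
\]
So $\widetilde K$ is within Hilbert-Schmidt distance $C$ of an
orthogonal projection, as required.

\emph{The second bound in (\ref{claims}).} Let $\omega,\tilde\omega$ be
the symbols of $K_\beta,\widetilde K$, and let $A,\widetilde A$ be their
Hankel matrices in (\ref{hankel}). For an entire periodic function $f$,
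put $f^\sharp(\phi)=e^{-a\sigma}f(\phi-i\sigma)$. Shifting the contour
gives $\hat f(j)=e^{-(j-a)\sigma}\widehat{f^\sharp}(j)$. So the Hankel
matrix of $f$ has squared Hilbert-Schmidt norm
\begin{equation}\label{HS}
    \sum_{j>a}(j-a)|\hat f(j)|^2\le\sigma^{-1}\|f^\sharp\|_{L^2}^2 .
\end{equation}
For $|\phi|\le\pi$ put $v=|\phi|/\rho$. We have $\alpha\sigma^3\le1$,
$w\sigma=\sqrt\kappa$ and $\alpha\sigma\phi^2=\sqrt\kappa\,v^2$.
Therefore
\[
    e^{-a\sigma}\bigl|e^{2i\alpha\sin(\phi-i\sigma)}\bigr|
    =e^{2\alpha\sinh\sigma\cos\phi-a\sigma}
    \le Ce^{\sqrt\kappa(1-2v^2/5)} .
\]
Also $|2u\sin(\phi-i\sigma)|\le2v+C$. Since
$|g(s-i\sigma)|=e^{1/2}g(s)$, we have $|u\psi(\phi-i\sigma)|\le C$.
Consequently
\begin{equation}\label{envelope}
    |\omega^\sharp(\phi)|+|\tilde\omega^\sharp(\phi)|
    \le Ce^{\sqrt\kappa(1-v^2/3)} .
\end{equation}
Next, $2\sin=e^{\sigma^2/2}(2\sin)*g$. The function $\psi_0-2\sin$
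vanishes on $[-6\rho,6\rho]$, and its modulus at $x$ is at most $4|x|$.
For $v\le3$ it follows that
\[
    |u|\,\bigl|(\psi-2\sin)(\phi-i\sigma)\bigr|
    \le\frac C\rho\int_{|s|>3\rho}|s|\,g(s)\,ds\le Ce^{-9\kappa/2}.
\]
With (\ref{envelope}), this shows that
$|\omega^\sharp-\tilde\omega^\sharp|\le Ce^{-3\sqrt\kappa}$ for $v\le3$.
For $v>3$ we use (\ref{envelope}) alone. As $\rho/\sigma=\sqrt\kappa$,
(\ref{HS}) now yields
\[
    \|A\|_2+\|\widetilde A\|_2\le C\kappa^{1/4}e^{\sqrt\kappa},\qquad
    \|A-\widetilde A\|_2\le C\kappa^{1/4}e^{-2\sqrt\kappa}.
\]
Hence $\|A^2-\widetilde A^2\|_1\le C\sqrt\kappa\,e^{-\sqrt\kappa}\le C$.
\end{proof}

\begin{lmm}\label{lm-out}
If $z=\alpha^2e^{i\vartheta}$ and $|\vartheta|\le\pi$, then
$\|e^{z-\alpha^2}P_z\|_a\le Ce^{-c\alpha|\vartheta|}$.
\end{lmm}
\begin{proof}
We have
$e^{z-\alpha^2}P_z(\lambda)=e^{i\vartheta|\lambda|}P_{\alpha^2}(\lambda)$.
So the norm is at most $1$, and we may assume that $\alpha$ is large and
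$|\vartheta|\ge8/\alpha$. The set $B=\Z\cap[0,\alpha]$ is disjoint from
the window. Since
\[
    |\lambda|=\sum_{x\in S,\ x\ge0}x+\sum_{x\notin S,\ x<0}|x|,
\]
the norm is at most
\[
    \E\,\Bigl|\E\Bigl(\prod_{x\in S\cap B}e^{i\vartheta x}
    \Bigm|S\setminus B\Bigr)\Bigr| ,
\]
computed under $P_{\alpha^2}$. By martingale convergence, it suffices to
bound this quantity with $S\setminus B$ replaced by $S\cap W$, where $W$
is finite and disjoint from $B$. It is then the sum of the moduli of the
coefficients of the polynomial (\ref{gen}) for $W\cup B$, after we set
$v_x=e^{i\vartheta x}$ on $B$. Apply Lemma~\ref{lm-coef} and
(\ref{orthogonal}), and keep only the entries of the commutator that lie
in $B\times B$. We obtain the bound $e^{-\Sigma/2}$, where
\[
    \Sigma:=\sum_{x,y\in B}\bigl(1-\cos\vartheta(x-y)\bigr)
    K_\alpha(x,y)^2 .
\]

It remains to show that $\Sigma\ge c\alpha|\vartheta|$. Take
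$\beta=\alpha$ and put $b_x=(J_x,J_{x+1})\in\R^2$, so that
$(x-y)K_\alpha(x,y)=\alpha\det(b_x,b_y)$. Let
$D_x=J_{x+1}^2-J_xJ_{x+2}=\det(b_{x+1},b_x)$. The recurrence
$J_x+J_{x+2}=\frac{x+1}{\alpha}J_{x+1}$ gives
\[
    D_x=J_x^2+J_{x+1}^2-\frac{x+1}\alpha J_xJ_{x+1},\qquad
    D_{x+1}-D_x=-\frac{J_{x+1}J_{x+2}}\alpha .
\]
On $B$ we thus have $D_x\asymp|b_x|^2$ and $D_{x+1}/D_x=1+O(1/\alpha)$.
Since $J_0^2+J_1^2\sim1/(\pi\alpha)$, it follows that
$D_x\asymp|b_x|^2\asymp1/\alpha$ on $B$. In particular
$K_\alpha(x+1,x)^2\ge c$, which settles the case $|\vartheta|\ge1/2$.

Cramer's rule in the basis $b_x,b_{x+1}$ also shows that
$|\det(b_x,b_y)|+|\det(b_{x+1},b_y)|\ge c/\alpha$ for $x,y\in B$. Hence
\[
    K_\alpha(x,y)^2+K_\alpha(x+1,y)^2\ge c(x-y)^{-2}\qquad(x>y).
\]
For $|\vartheta|<1/2$, sum this over $0\le y\le\alpha/2$ and
$1\le|\vartheta|(x-y)\le2$. There are at least $c\alpha/|\vartheta|$
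such pairs, and each contributes at least $c\vartheta^2$ to $\Sigma$.
\end{proof}

\subsection{New results}

From now on $\alpha=\sqrt n$, unless stated otherwise. Put
\[
    \Delta_{n,m}:=M_n-\sum_{j<2m}\frac{\tau_j(n)}{j!}P_n^{(j)},
\]
where $P_n^{(j)}(\lambda)=C_j(n,|\lambda|)P_n(\lambda)$ is the $j$th
derivative of $P_z(\lambda)$ at $z=n$. Thus $\Delta_{n,1}=M_n-P_n$. We
begin with a non-uniform estimate.

\begin{thm}\label{thm-window}
Let $n^{1/6}\le w\le\sqrt n/2$. Let $\cE$ be an event determined by
$S\cap[a,\infty)$, and put $p(\cE):=\sup_{\beta\in\cI}P_{\beta^2}(\cE)$.
Then, for every $m\ge1$,
\begin{equation}\label{window}
    \|\one_\cE\Delta_{n,m}\|_a
    =O_m\Bigl(\Bigl(\frac w{\sqrt n}\Bigr)^m\sqrt{p(\cE)}\Bigr).
\end{equation}
Moreover,
\begin{equation}\label{local}
    \|\one_\cE P_{\beta^2}\|_a\le C\sqrt{p(\cE)}
    \qquad\bigl(\beta\in\C,\ |\beta-\alpha|\le1/(3\rho)\bigr).
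\end{equation}
\end{thm}
\begin{proof}
The function $\log\|\one_\cE P_{\beta^2}\|_a$ is subharmonic in $\beta$.
It is at most $C$ on the disc $|\beta-\alpha|\le1/\rho$, by
Lemma~\ref{lm-in}, and at most $\log p(\cE)$ on the diameter $\cI$.
Seen from the concentric disc of one third the radius, the diameter has
harmonic measure at least $1-\frac4\pi\arctan\frac13>\frac12$ in either
half-disc. This proves (\ref{local}).

Since $|\sqrt z-\alpha|\le|z-n|/\alpha$, the first condition of
Proposition~\ref{prop-dep} holds for $\tilde f(z)=\one_\cE P_z$, with
$\delta=3\rho$ and $\Lambda=C\sqrt{p(\cE)}$. On $|z|=n$, the norm of
$e^{z-n}\tilde f(z)$ is at most $p(\cE)$, and it is also bounded by
Lemma~\ref{lm-out}. The geometric mean of the two bounds gives the
second condition, and (\ref{window}) follows.
\end{proof}

Let $\|\mu\|_{(k)}$ be the total variation norm of the image of $\mu$
under $\lambda\mapsto(\lambda_1,\dots,\lambda_k)$, and let $\theta$ be
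as in (\ref{main}).

\begin{thm}\label{thm-rows}
For every $m\ge1$, uniformly in $n,k\ge1$,
\[
    \|\Delta_{n,m}\|_{(k)}=O_m(\theta^m).
\]
In particular, $\dtv(n,k)\le C\theta$.
\end{thm}
\begin{proof}
By (\ref{ortho}) and the Cauchy-Schwarz inequality, every event $\cE$
satisfies
\begin{equation}\label{crude}
    |\Delta_{n,m}|(\cE)\le M_n(\cE)+O_m\bigl(\sqrt{P_n(\cE)}\bigr).
\end{equation}
So we may assume that $\theta$ is small. Consider the windows with
$w_i=2^ibk^{2/3}n^{1/6}$ for $0\le i\le I$. Here $b$ is a large
constant, and $I$ is the last index with $w_I\le\sqrt n/2$. Their
parameters are $\rho_i^2=2^ib\theta$ and $\kappa_i=(2^ib)^{3/2}k$.

Let $\mathcal D_i$ be the event that the $i$th window contains fewer
than $k$ points. By (\ref{count}) and Chernoff's bound for Bernoulli
sums, $P_{\beta^2}(\mathcal D_i)\le e^{-c\kappa_i}$ whenever
$|\beta-\alpha|\le1/\rho_i$ and $\beta$ is real. Put
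$\cE_0=\mathcal D_0^c$ and $\cE_i=\mathcal D_{i-1}\setminus\mathcal D_i$.
On $\cE_i$, the $i$th window determines the first $k$ rows. Hence
(\ref{window}) gives
\[
    \|\Delta_{n,m}\|_{(k)}
    \le\sum_{0\le i\le I}O_m\bigl((2^i\theta)^me^{-c2^i}\bigr)
    +|\Delta_{n,m}|(\mathcal D_I).
\]
The sum is $O_m(\theta^m)$. We have $\kappa_I\ge\sqrt n/8$ and
$M_n\le e\sqrt n\,P_n$. So by (\ref{crude}) the last term is
$O_m(e^{-c\sqrt n})$, which suffices because $\theta\ge n^{-1/3}$.
\end{proof}

\section{Applications. II. Longest increasing subsequences}
\label{sec:App2}

Call a smooth function on $\R$ \emph{rapidly decreasing} if it and each
of its derivatives decay at some exponential rate at $\pm\infty$. We
will use the Landau-Kolmogorov inequality: for supremum norms on an
interval of length $\ell$, and $0<q<J$,
\begin{equation}\label{LK}
    \|f^{(q)}\|=O_J\bigl(\ell^{-q}\|f\|
    +\|f\|^{1-q/J}\|f^{(J)}\|^{q/J}\bigr).
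\end{equation}

We first need the expansion of $\Psi(r,l):=P_r(\lambda_1\le l)$. For $t$
bounded below, it is due to Bornemann \cite{Bor}. We give a proof
because we need uniformity in the left tail.

\begin{lmm}\label{lm-pois}
There are functions $G_0=F,G_1,G_2,\dots$, with $F'$ and all $G_j$
$(j\ge1)$ rapidly decreasing, such that for every $m\ge1$, uniformly in
$r\ge1$ and $l\in\Z$,
\[
    \Psi(r,l)=\sum_{j<m}G_j(t)\,r^{-j/3}+O_m(r^{-m/3}),\qquad
    t=t_l(r):=\frac{l-2\sqrt r}{r^{1/6}} .
\]
\end{lmm}
\begin{proof}
Let $r$ be large, and put $h=r^{-1/6}$, $t_+=\max\{t,0\}$,
$T=1+\max\{-t,0\}$. Assume first that $|t|\le\log^2r$.

\emph{An expansion with a growing remainder.} By (\ref{gen}) and
(\ref{hankel}), $\Psi=\det(1-A^2)$ with
$A=(J_{l+1+i+j}(2\sqrt r))_{i,j\ge0}$. Let $z=1/T+i\xi$ and
\[
    \Phi_h(z)=2h^{-3}(\sinh hz-hz)-tz .
\]
The contour integral for the Bessel function shows that $A=BB^{\mathsf T}$,
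where $B(j,\xi)=(h/2\pi)^{1/2}e^{\Phi_h(z)/2-(j+1/2)hz}$ for
$|\xi|\le\pi/h$. Thus $\Psi=\det(1-\cA_h^2)$, where $\cA_h=B^{\mathsf T}B$
acts on $L^2(\R)$ with the kernel
\[
    \cA_h(\xi,\xi')=\frac{e^{(\Phi_h(z)+\Phi_h(z'))/2}}{2\pi}\cdot
    \frac h{2\sinh(h(z+z')/2)}\qquad(|\xi|,|\xi'|\le\pi/h).
\]
The limit $\cA_0$ has $\Phi_0=z^3/3-tz$ and last factor $1/(z+z')$. The
same factorization of the Airy kernel gives $\det(1-\cA_0^2)=F(t)$. For
$h\ge0$ we have $\Re\Phi_h\le C-2\xi^2/(5T)-t_+$. In particular
$\|\cA_0\|_2^2\le CT^{3/2}$.

The formula for $\cA_h$ is even in $h$. For $|\xi|,|\xi'|\le h^{-1/5}$,
Taylor's theorem gives
\[
    \cA_h=\cA_0\cdot\Bigl(\sum_{j<m}h^{2j}p_j(z,z')
    +O_m\bigl(h^{2m}(1+|z|+|z'|)^{5m}\bigr)\Bigr),
\]
where the polynomials $p_j$ do not depend on $t$, and $p_0=1$. Outside
this square, the kernels $\cA_h$ and $\cA_0p_j$ have $L^2$ norms smaller
than any power of $h$; here we use $|\sinh\zeta|\ge\Re\zeta$. So $\cA_h$
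has an expansion in $h^2$ in Hilbert-Schmidt norm. Its coefficients and
their $t$-derivatives are bounded by powers of $T$ times $e^{-t_+}$, and
its remainder by $h^{2m}$ times a power of $T$.

The function $\det(1-\cA^2)$ is entire on the Hilbert-Schmidt class and
is bounded by $\exp\|\cA\|_2^2$. Cauchy's estimates on balls of radius
$2$ about $\cA_0$ therefore give an absolute constant $C_0$ such that
\begin{equation}\label{rough}
    \Psi=\sum_{j<m}G_j(t)h^{2j}+O_m\bigl(h^{2m}e^{C_0T^{3/2}}\bigr),
    \qquad
    G_j^{(q)}(t)=O_{j,q}\bigl(e^{C_0T^{3/2}-t_+}\bigr)
\end{equation}
for $j+q\ge1$. The $G_j$ do not depend on the abscissa of the contour,
so we may keep it locally fixed when differentiating in $t$.

\emph{The left tail.} Apply (\ref{count}) with $\alpha=\beta=\sqrt r$
and $w=|t|r^{1/6}$. Since the count is a Bernoulli sum, we get
$\Psi\le e^{-c_0T^{3/2}}$ for large $T$, with $c_0$ absolute. Fix $j$,
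put $\ve=c_0/(4j+4)$, and choose $m>j$ with $2m\ve\ge C_0+c_0$. Given a
large negative $t$, let $h_0=e^{-\ve T^{3/2}}$. The values
$h\in[h_0,2h_0]$ for which $l=2h^{-3}+t/h$ is an integer are
$O(h_0^4)$-dense. At each of them, (\ref{rough}) shows that the
polynomial $\sum_{i<m}G_i(t)h^{2i}$ is $O_m(e^{-c_0T^{3/2}})$. Lagrange
interpolation gives $G_j(t)h_0^{2j}=O_m(e^{-c_0T^{3/2}})$, and so
$G_j(t)=O_j(e^{-c_0T^{3/2}/2})$. By (\ref{rough}) and (\ref{LK}), with
$\ell=1$ and $J$ large, each derivative of $G_j$ decays exponentially at
$-\infty$ as well. At $+\infty$ the decay is contained in (\ref{rough}).

\emph{Uniformity.} Fix $m$, and let $b=4m/c_0$. If $T$ is large and
$T^{3/2}\ge b\log(1/h)$, then $\Psi$ and every $G_j(t)$ are
$O_j(h^{2m})$. Otherwise $e^{C_0T^{3/2}}=O(h^{-bC_0})$. We then use
(\ref{rough}) with more than $m+bC_0$ terms, and discard the extra ones,
whose coefficients are bounded. This proves the lemma for
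$|t|\le\log^2r$. At the two ends of this range, $\Psi$ is within
$O_m(h^{2m})$ of $0$ and of $1$, respectively. The remaining $l$ are
covered by the monotonicity of $\Psi$ in $l$.
\end{proof}

The first coefficient was computed in \cite{BJ,Bor}; it is
$G_1=-\frac{t^2}{60}F'-\frac1{10}F''$.

\begin{thm}\label{thm-LIS}
There are rapidly decreasing functions $F_1,F_2,\dots$ such that for
every $m\ge1$, uniformly in $n\ge1$ and $l\in\Z$,
\[
    \Pr(L_n\le l)=F(t)+\sum_{1\le j<m}F_j(t)\,n^{-j/3}+O_m(n^{-m/3}),
    \qquad t=\frac{l-2\sqrt n}{n^{1/6}} .
\]
The first of them is $F_1=-\frac{t^2}{60}F'-\frac35F''$.
\end{thm}
\begin{proof}
By monotonicity in $l$, we may assume that $t\ge-\log^2n$ and that $n$
is large. Take $w=2n^{1/6}\log^2n$, so that the window determines the
event $\{\lambda_1\le l\}$. By Theorem~\ref{thm-window}, for any fixed
$q\ge1$,
\begin{equation}\label{LIS-charlier}
    \Pr(L_n\le l)=\sum_{j<2q}\frac{\tau_j(n)}{j!}\,
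    \partial_r^j\Psi(n,l)+O_q(n^{-q/6}).
\end{equation}
Let $H(r)=\sum_{i<q}G_i(t_l(r))r^{-i/3}$, and consider the interval
$|r-n|\le\ell:=n^{2/3}/\log^2n$. There $\Psi-H=O_q(n^{-q/3})$ by
Lemma~\ref{lm-pois}. The $J$th derivative of $\Psi$ is $O_J(\ell^{-J})$,
by Lemma~\ref{lm-in} and Cauchy's estimates. The same holds for $H$,
because
\begin{equation}\label{dt}
    \frac{dt_l}{dr}=-r^{-2/3}-\frac{t_l}{6r}.
\end{equation}
Now (\ref{LK}) with $J=2j$ shows that the $j$th derivative of $\Psi-H$
is $O_{j,q}(\ell^{-j}n^{-q/6})$. Since $\tau_j(n)=O_j(n^{j/2})$, we may
replace $\Psi$ by $H$ in (\ref{LIS-charlier}).

By (\ref{dt}), for $j\ge1$ the product $\tau_j(n)H^{(j)}(n)$ is a finite
sum of terms $n^{-i/3}f(t)$, with $i\ge j/2$ an integer and $f$ rapidly
decreasing. We take $q=2m$ and collect equal powers of $n$. The only
contributions of order $n^{-1/3}$ are $G_1$ and the term $-\frac12F''$
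coming from $j=2$.
\end{proof}

\begin{cor}\label{cor-local}
Put $h=n^{-1/6}$. Then
\[
    \sum_{l\in\Z}\bigl|\Pr(L_n=l)-hF'(t_l(n)-h/2)\bigr|=O(n^{-1/3}),
\]
and each term of the sum is $O(n^{-1/2})$. Moreover,
\begin{equation}\label{k1}
    \dtv(n,1)\sim\frac{n^{-1/3}}4\int_\R|F'''(t)|\,dt .
\end{equation}
\end{cor}
\begin{proof}
Take differences in $l$ in Theorem~\ref{thm-LIS} and
Lemma~\ref{lm-pois}, with $m$ large. The remainders add up to
$O(n^{1-m/3})$ over $1\le l\le n$, and the other $l$ carry negligible
mass. The first two statements follow from Taylor's formula. For the
last, $F_1-G_1=-\frac12F''$. So the two probabilities of $l$ differ by
$-\frac12h^3F'''(t_l(n))$, up to errors whose sum is $O(h^3)$.
\end{proof}

\begin{cor}\label{cor-mom}
Both $n^{-1/6}(\E L_n-2\sqrt n-\frac12)$ and
$n^{-1/3}\operatorname{Var}L_n$ have complete asymptotic expansions in
powers of $n^{-1/3}$. With $\mu_j:=\int t^j\,dF(t)$, they begin
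\begin{align*}
    \E L_n&=2\sqrt n+\mu_1n^{1/6}+\frac12+\frac{\mu_2}{60}\,n^{-1/6}
    +O(n^{-1/2}),\\
    \operatorname{Var}L_n&=(\mu_2-\mu_1^2)\,n^{1/3}
    +\frac{\mu_3-\mu_1\mu_2}{30}-\frac{67}{60}+O(n^{-1/3}).
\end{align*}
\end{cor}
\begin{proof}
Let $G=F+\sum_{1\le j<m}F_jh^{2j}$, and let $\varphi$ be a polynomial.
Since $1\le L_n\le n$, Theorem~\ref{thm-LIS} gives
\[
    \E\varphi(L_n)=\sum_{l\in\Z}\varphi(l)
    \bigl(G(t_l(n))-G(t_l(n)-h)\bigr)+O(n^{\deg\varphi+1-m/3}).
\]
By Poisson summation, the sum differs by less than any power of $h$ from
the corresponding integral, which is
\[
    \int_\R\int_0^1\varphi(2\sqrt n+t/h+s)\,ds\,dG(t).
\]
It remains to take $\varphi$ of degree one and two, and to note that
$\int t\,dF_1=\mu_2/60$ and $\int t^2\,dF_1=\mu_3/30-6/5$.
\end{proof}

\section{Applications. III. The exact order of the distance}
\label{sec:App3}

The lower bound comes from a linear statistic of the window whose
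variance is bounded and whose mean moves with $\alpha$ at speed $\rho$.
Fixing $|\lambda|$ then lowers its variance by an amount of order
$\rho^2$.

\begin{lmm}\label{lm-low}
There are absolute constants $\kappa_1,\rho_1>0$ such that
$\|M_n-P_n\|_a\ge c\rho^2$ whenever $\kappa\ge\kappa_1$ and
$\rho\le\rho_1$.
\end{lmm}
\begin{proof}
Let $\chi(x)=\min\{1,(x-a-1)_+/w\}$, $f(x)=\chi(x)+\chi(x+1)$ and
$Y=\sum_{x\in S}f(x)$. The function $f$ vanishes for $x\le a$, takes
values in $[0,2]$, and has Lipschitz constant $2/w$. Let $\eta(\beta)$
and $\nu(\beta)$ be the mean and the variance of $Y$ under
$P_{\beta^2}$. From (\ref{kernel}) and
$\partial_\beta J_x=J_{x-1}-J_{x+1}$ we get
\[
    \partial_\beta K_\beta(x,y)=J_xJ_{y+1}+J_{x+1}J_y .
\]

\emph{The mean.} By the Bessel recurrence and Lemma~\ref{lm-bessel},
\begin{equation}\label{mean}
    \eta'(\beta)=2\sum_xf(x)J_xJ_{x+1}
    =\frac2\beta\sum_x\chi(x)\,xJ_x^2\asymp\rho\qquad(\beta\in\cI).
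\end{equation}

\emph{The variance.} We have
$\nu=\frac12\sum_{x,y}(f(x)-f(y))^2K_\beta(x,y)^2$. Put
$q(x,y)=(f(x)-f(y))^2/(x-y)$ and $q(x,x)=0$. Then
\[
    \nu'=\beta\sum_{x,y}q(x,y)\bigl(J_x^2J_{y+1}^2-J_{x+1}^2J_y^2\bigr)
    =\beta\sum_{x,y}\bigl(q(x,y-1)-q(x-1,y)\bigr)J_x^2J_y^2 .
\]
The last bracket vanishes if $x,y\le a$, and its modulus is always at
most $C/(w(w+|x-y|))$. For $0\le\beta\le\alpha+w$, it follows that
\[
    |\nu'(\beta)|\le\frac{C\alpha}w\sum_{x>a}J_x^2
    \sum_y\frac{J_y^2}{w+(a-y)_+} .
\]
By (\ref{laplace}) with $\tau=1/w$, the sum over $x$ is at most
$C\rho\,e^{(\beta-\alpha)/w}$. Splitting the sum over $y$ dyadically and
using $\tau=2^{-i}/w$, we bound it by $C\sum_i2^{-i/2}\rho/w$. Hence
$|\nu'(\beta)|\le Cw^{-1}e^{(\beta-\alpha)/w}$. Since $\nu(0)=0$,
\begin{equation}\label{var}
    \nu(\beta)\le C,\qquad|\nu'(\beta)|\le C\rho/\kappa
    \qquad(\beta\in\cI).
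\end{equation}

\emph{The tails.} We use a bound known from \cite{BD} for kernels of
finite rank, and recall why it holds. Let $\beta\in\cI$ and $K=K_\beta$.
Then $\E e^{\pm Y}$ is the determinant of $Ke^{\pm f}K$ on the range of
$K$. Expand $e^{\pm f}$ by Duhamel's formula about the block diagonal
part of $f$ with respect to $K$. The first-order term disappears after
compression by $K$, so that
\[
    \|K(e^{\pm f}-e^{\pm KfK})K\|_1\le C\|(1-K)fK\|_2^2=C\nu .
\]
Thus $\E e^{\pm Y}\le e^{\pm\eta+C\nu}$. Put $Z=Y-\eta(\alpha)$. By
(\ref{mean}) and (\ref{var}), $p(\{|Z|\ge s\})\le Ce^{-s}$.

Now apply Theorem~\ref{thm-window} to the events $\{s\le|Z|<s+1\}$,
$s=0,1,\dots$, and identify measures with their images on the window.
We get
\begin{equation}\label{weighted}
    \int Z^4\,d|\Delta_{n,1}|\le C\rho^2,\qquad
    \int Z^2\,d|\Delta_{n,2}|\le C\rho^4 .
\end{equation}
We also find that $\eta(\beta)-\eta(\alpha)$ and
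\[
    \gamma(\beta):=\int Z^2\,dP_{\beta^2}
    =\nu(\beta)+(\eta(\beta)-\eta(\alpha))^2
\]
are analytic and bounded by $C$ on $|\beta-\alpha|\le1/(3\rho)$. So
$|\nu'''|\le C\rho^3$ on the disc of half that radius. With (\ref{var})
and (\ref{LK}), this gives $|\nu''(\alpha)|\le C\rho^2/\sqrt\kappa$.

\emph{Conclusion.} We have
$\Delta_{n,1}=\Delta_{n,2}-\frac n2P_n''+\frac n3P_n'''$. By
(\ref{weighted}), Cauchy's estimates for $\gamma$, and
$1/\alpha\le\rho^3$,
\[
    \int Z^2\,d\Delta_{n,1}=-\frac{\gamma''(\alpha)}8+O(\rho^4)
    =-\frac{\eta'(\alpha)^2}4
    +O\Bigl(\frac{\rho^2}{\sqrt\kappa}+\rho^4\Bigr).
\]
For large $\kappa$ and small $\rho$, the modulus of this is at least
$c\rho^2$, by (\ref{mean}). The Cauchy-Schwarz inequality and
(\ref{weighted}) then give $c\rho^4\le C\rho^2\|\Delta_{n,1}\|_a$.
\end{proof}

\begin{thm}\label{thm-exact}
For all $n,k\ge1$, we have
$\dtv(n,k)\asymp\min\{1,(k^2/n)^{1/3}\}$.
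\end{thm}
\begin{proof}
The upper bound is in Theorem~\ref{thm-rows}. Since $\dtv(n,k)$ is
nondecreasing in $k$, we may assume that $k\le\sqrt n$. Let $\ve$ be a
small absolute constant.

Suppose that $k\ge\kappa_1/\ve$, and choose $w$ so that $\kappa=\ve k$.
Then $\rho^2=\ve^{2/3}\theta$. The event $\cE=\{X_a\ge k\}$ has
$p(\cE)\le C\ve$, by (\ref{count}) and Markov's inequality. Its
complement is $\{\lambda_k-k<a\}$, and there the first $k$ rows
determine the window. By Lemma~\ref{lm-low} and (\ref{window}),
\[
    2\dtv(n,k)\ge\|\Delta_{n,1}\|_a-\|\one_\cE\Delta_{n,1}\|_a
    \ge(c-C\sqrt\ve)\rho^2 ,
\]
which proves the claim in this case.

If $k<\kappa_1/\ve$, it suffices to know that $\dtv(n,1)\ge cn^{-1/3}$.
For large $n$ this follows from (\ref{k1}). For bounded $n$ it follows
from $\dtv(n,1)\ge P_n(\lambda_1>n)>0$.
\end{proof}

\section{Comparative discussions}
\label{sec:cd}

\subsection{The total variation distance}

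For Bernoulli sums with mean at least one, the distance to the Poisson
law is of exact order $\theta=\sum p_j^2/\sum p_j$ \cite{BH}, and the
Charlier expansion holds to all orders in total variation \cite{ZH}.
Theorems~\ref{thm-rows} and \ref{thm-exact} have the same form, with
$(k^2/n)^{1/3}$ in the role of $\theta$. Lemma~\ref{lm-in} takes the
place of the growth condition of \cite{ZH}, and the factor
$\sqrt{p(\cE)}$ in (\ref{window}) is the analogue of the square root of
a Poisson tail in the non-uniform bounds of that paper.

Total variation estimates for combinatorial structures of fixed size
usually rest on a representation by independent variables conditioned on
a weighted sum; see Arratia and Tavar\'e \cite{AT}. The rows of a
Plancherel partition remain strongly dependent after Poissonization, so
that route is closed. Borodin, Okounkov and Olshanski \cite{BOO}
de-Poissonized correlation functions of fixed order, which leads to weak
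limits. We know of no earlier estimate tending to zero for $\dtv(n,k)$,
even for $k=1$.

The inequalities of Section~\ref{sec:tools} have a physical reading. The
quantity $\cN(L)$ is the norm of a quasi-free functional on the fermion
algebra, and maximizing over unitary operators is the device of
Uhlmann's theorem on transition probabilities \cite{Uhl}. Inequality
(\ref{orthogonal}) is the familiar bound for the overlap of two Slater
determinants.

\subsection{Longest increasing subsequences}

Theorem~\ref{thm-LIS} proves the rate $n^{-1/3}$ conjectured by
Forrester and Mays \cite{FM}. The form of the expansion, the explicit
coefficients, and the formulas of Corollary~\ref{cor-mom} were found by
Bornemann \cite{Bor}, whose Poissonized expansion is unconditional. His
expansion for $L_n$ is for bounded $t$ and assumes the tameness
hypothesis, and his moment formulas also assume uniformity in the tails.
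Our contribution here is to prove these statements with neither
assumption. We do not prove the tameness hypothesis itself. The growth
estimate for which it was introduced is supplied by Lemma~\ref{lm-out}.
As far as we know, even the local limit theorem in
Corollary~\ref{cor-local} had no unconditional proof.

\end{document}
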